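\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\bi}{\mathbf i}
\newcommand{\cl}{\mathrm{cl}}

\begin{document}

\title{Resurgence of Super Quantum Airy Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
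A super quantum Airy structure determines a unique free energy, which is a formal power series. We show that for finite-dimensional structures of finite order this series is Gevrey-1 on a fixed polydisc. We prove that it is resurgent for every quadratic structure, and for every structure whose classical variety has the expected dimension, which is automatic when there is one bosonic variable. The thresholds are sharp: we give a structure of order three in two variables whose free energy is not resurgent. The main ingredient is a proof that WKB solutions of linear systems of arbitrary rank are resurgent, with no assumption on their turning points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Quantum Airy structures \cite{KS,ABCD} are systems of differential operators that encode the topological recursion. Their supersymmetric version was developed by Bouchard, Ciosmak, Hadasz, Osuga, Ruba and Su{\l}kowski \cite{BCHORS}, whose main theorem attaches to each such system a unique free energy $F=\sum_g\hbar^gF_g$. The formal side of this theorem is by now well understood. It has been recast in terms of ideals \cite{BCJ}, and extended to arbitrarily many extra variables \cite{AKOO,BBD}.

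Much less is known about $F$ as an analytic object. The closest result is due to Ruba \cite{Ruba}, and concerns finite-dimensional bosonic structures that are quadratic and span a Lie algebra. For these the $F_g$ converge on a common neighbourhood of the origin, while the sum over $g$ may diverge. For infinite-dimensional structures coming from spectral curves, Borot, Eynard and Giacchetto \cite{BEG} proved factorial bounds. Series of this kind are widely expected to be \emph{resurgent}, in the sense that their Borel transforms have endless analytic continuation; see \cite{HFT} for related conjectures.

The purpose of this paper is to add resurgence to the existence and uniqueness theorem, and to find exactly how far this can be done. Consider finite-dimensional structures of order at most $d$, with $n$ bosonic variables and any number of fermionic ones, the extra fermionic variable of \cite{BCHORS} included. We show that their free energies are always Gevrey-1, and that
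\begin{center}
\emph{they are all resurgent if and only if $d\le2$ or $n\le1$.}
\end{center}
Resurgence also holds in any order and dimension when the classical variety has dimension $n$. For infinite order or infinite dimension no general analytic statement is possible.

The case $n=1$ already contains the resurgence of WKB solutions of ordinary differential equations with polynomial coefficients. For Schr\"odinger equations this problem goes back to Voros \cite{Voros} and \'Ecalle \cite{Ecalle}. After much work, including \cite{GT}, it was solved by Nikolaev \cite{Nik} for simple turning points. Equations of higher order have a far more complicated Stokes geometry (see \cite{Iwaki}), and to our knowledge their resurgence was open. We prove it for systems of any rank with arbitrary turning points. Unlike \cite{Nik}, we obtain no bounds at infinity in the Borel plane, so we make no claim about Borel summability.

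Several ideas in the proofs have earlier sources. We continue each term of a Dyson series by deforming its integration chain, as Pham \cite{Pham} does for exponential integrals and Sauzin \cite{Sauzin} for convolution products. The new point is a deformation that is uniform in the number of integrations, and along which periods grow linearly; this bound is an analogue of the support property of \cite{KS08}. We also use a norm in the style of Boutet de Monvel and Kr\'ee \cite{BK}, a dimension count in the style of Bernstein \cite{Bernstein}, and a theorem of Kamimoto and Sauzin \cite{KSa} on nonlinear operations.

\subsection{Outline}

Section \ref{s:main} states the main theorem and proves the Gevrey bound. Section \ref{s:wkb}, which is independent of Airy structures, treats WKB solutions of linear systems. Section \ref{s:red} reduces Airy structures to such systems. Section \ref{s:ex} contains the examples that show sharpness, and section \ref{s:concl} lists open questions.

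\section{The Free Energy and its Borel Transform}\label{s:main}

\subsection{Background and Notation}

We work over $\C$ and follow \cite[\S2.1]{BCHORS}. Let $V$ have finite dimension $(n|m)$. The coordinates $x_a$ on $V\oplus\C^{0|1}$ are the extra odd variable $x_0=\theta_0$, the even variables $x=(x_1,\dots,x_n)$, and the odd variables $x_{n+\alpha}=\theta_\alpha$. We set $\deg x_a=\deg\hbar\partial_a=1$ and $\deg\hbar=2$.

A \emph{super quantum Airy structure of finite order} is a family of operators
\[
L_i=\hbar\partial_i+L_i^{\ge2},\qquad 1\le i\le n+m,
\]
where $L_i^{\ge2}$ is a polynomial in $x_a,\hbar\partial_a,\hbar$ with the parity of $x_i$ and with all terms of degree at least two. The left ideal $\mathfrak L$ that they generate in the completed Weyl algebra must satisfy $[\mathfrak L,\mathfrak L]\subseteq\hbar\mathfrak L$. The \emph{order} is the largest degree that occurs, and the structure is \emph{quadratic} if the order is at most two. We never assume that the $L_i$ span a Lie superalgebra.

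By \cite[Theorem 2.10]{BCHORS} there is a unique even formal series $F$, with all terms of degree at least three and none independent of the $x_a$, such that $Z=e^{F/\hbar}$ is annihilated by the $L_i$. We write
\[
F=\sum_IF_I(x,\hbar)\,\theta^I,\qquad F_I=\sum_{g\ge0}\hbar^gF_{g,I}(x),
\]
where $I$ runs over the subsets of $\{0,\dots,m\}$ of even size.

For $j\le n$, let $H_j(x,y)$ be the classical limit of $L_j$ with all odd variables and odd momenta set to zero; here $y_k$ stands for $\hbar\partial_k$. The \emph{classical variety} is $\Sigma=\{H_1=\dots=H_n=0\}\subseteq\C^{2n}$. It is smooth of dimension $n$ at the origin, but may have other components of larger dimension.

\begin{definition}
The \emph{Borel transform} of $f=\sum f_g\hbar^g$ is $\hat f=\sum f_g\xi^g/g!$. If the $f_g$ are holomorphic on a complex manifold $U$, we call $f$ \emph{Gevrey-1} if $\hat f$ converges near $U\times\{0\}$, and \emph{Borel-entire} if it converges on $U\times\C$.

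A Lipschitz path is \emph{$(\ell,\Omega)$-allowed} if it has length less than $\ell$, starts at $0$, and afterwards avoids $\Omega$. A Gevrey-1 series $f\in\C[[\hbar]]$ is \emph{resurgent} if for every $\ell$ there is a finite set $\Omega$ such that $\hat f$ continues analytically along all $(\ell,\Omega)$-allowed paths.
\end{definition}

This is the definition of \cite{KSa}, whose Borel transform is the derivative of ours. Gevrey-1 series are stable under products, derivatives, exponentials and inversion of units, and Borel-entire series under products and derivatives. Multiplication by $\hbar$ acts on $\hat f$ as $\partial_\xi^{-1}=\int_0^\xi$. Hence multiplication by a Borel-entire series preserves continuability along any given path. We also need the following result.

\begin{theorem}[{\cite[Theorem 1.3]{KSa}}]\label{t:KS}
If $\Phi\in\C\{w_1,\dots,w_r\}$ and $f_1,\dots,f_r$ are resurgent series without constant term, then $\Phi(f_1,\dots,f_r)$ is resurgent.
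\end{theorem}

\subsection{Main Theorem}

\begin{theorem}\label{t:main}
Let $(V,L)$ be a finite-dimensional super quantum Airy structure of finite order. There is a polydisc $\Delta\subset\C^n$ around the origin with the following properties.
\begin{enumerate}
\item[(a)] All $F_{g,I}$ are holomorphic on $\Delta$, and $|F_{g,I}|\le C^{g+1}g!$ there for some $C$.
\item[(b)] Suppose that $(V,L)$ is quadratic, or that $\dim\Sigma=n$. Then $\partial^\beta F_I(x,\hbar)$ is resurgent for every $x\in\Delta$, every $I$ and every multi-index $\beta$.
\end{enumerate}
On the other hand, there is a bosonic structure of order three with $n=2$ for which $F(x,\hbar)$ is not resurgent at any $x$ near the origin with $x_2\neq0$.
\end{theorem}

Part (b) covers all finite-dimensional examples of \cite[\S3]{BCHORS}. At $x=0$ it says that the amplitudes $\sum_g\hbar^gF_{g,k}[a_1,\dots,a_k]$ of the topological recursion are resurgent. The condition $\dim\Sigma=n$ always holds for $n\le1$, and the counterexample can be enlarged by variables with $L_i=\hbar\partial_i$. So we obtain the following.

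\begin{corollary}
The conclusion of {\rm(b)} holds for all finite-dimensional structures with $n$ even variables and order at most $d$ if and only if $n\le1$ or $d\le2$.
\end{corollary}

\begin{remark}
Let $P(z,\hbar\partial_z,\hbar)$ be any polynomial operator, and let $y_0$ be a simple root of its classical limit at $z_0$. A translation and a conjugation by $e^{p(z)/\hbar}$, with $p$ quadratic, turn a multiple of $P$ into an Airy structure with $n=1$. Thus the corresponding WKB solution, normalized at $z_0$, is resurgent near $z_0$.
\end{remark}

\subsection{The Gevrey Bound}

For $r,\rho>0$ let $\mathcal A_{r,\rho}$ be the space of series $f=\sum f_{g,\mu}\hbar^gx^\mu$, in all the coordinates $x_a$, such that
\[
\|f\|=\sum_{g,\mu}|f_{g,\mu}|\frac{r^{|\mu|}\rho^g}{(|\mu|+1)\cdots(|\mu|+g)}<\infty .
\]
The denominators are supermultiplicative, so this is a Banach algebra. Checking on monomials gives
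\begin{equation}\label{e:norms}
\|x_a\|=r,\qquad\|\hbar^g\|=\rho^g/g!,\qquad\|\hbar\partial_af\|\le(\rho/r)\|f\| .
\end{equation}
The denominator is at most $2^{|\mu|+g}g!$. So for $f\in\mathcal A_{r,\rho}$ the series $\hat f$ converges absolutely when $|x_j|\le r/2$ and $|\xi|\le\rho/2$.

\begin{proof}[Proof of Theorem \ref{t:main}(a)]
Take $\rho=r^2$ and put $p_a=\partial_aF$. The defining equations are
\[
p_i=-L_i^{\ge2}(x,\hbar\partial+p)\cdot1\qquad(i\ge1).
\]
Since $F$ is even, each of its monomials contains a variable other than $\theta_0$. Therefore $p_0=\partial_0\mathcal E^{-1}\sum_{i\ge1}x_ip_i$, where $\mathcal E=\sum_{i\ge1}x_i\partial_i$. The operators $\partial_0\mathcal E^{-1}x_i$ preserve the degree and have norm at most one.

Let $\pi_k$ be the largest norm of the part of degree at most $k$ of any $p_a$, so that $\pi_1=0$. The part of degree at most $k$ of $L_i^{\ge2}(x,\hbar\partial+p)\cdot1$ involves only the parts of $p$ of degree less than $k$. By \eqref{e:norms}, $\pi_k\le C(r+\pi_{k-1})^2$ whenever $r+\pi_{k-1}\le1$, with $C$ independent of $k$ and $r$. If $r\le\frac12$ and $4Cr\le1$, induction gives $\pi_k\le r$ for all $k$. Thus $p_a\in\mathcal A_{r,r^2}$, and the bound on $F$ follows by integration.
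\end{proof}

\section{WKB Solutions of Linear Systems}\label{s:wkb}

In this section we prove the following result.

\begin{theorem}\label{t:wkb}
Let $A(z,\hbar)$ be a square matrix that is Borel-entire on the complement of a finite subset of $\C$, with $A(z,0)$ rational. Let $\lambda(z)$ be a branch of an eigenvalue of $A(z,0)$ that is simple for generic $z$. Then there is a finite set $\cP\subset\C$ with the following property. Let $z_*\notin\cP$ and $\cU=\{z:[z_*,z]\cap\cP=\emptyset\}$. The system $\hbar u'=Au$ has a formal solution $u=e^{\int\lambda/\hbar}\phi$, with $\phi$ Gevrey-1 on $\cU$ and $\phi(z,0)\neq0$, such that:
\begin{enumerate}
\item for every $\ell$ and $z\in\cU$ there is a finite set $\Omega_\ell(z)$ such that $\hat\phi(z,\cdot)$ continues along all $(\ell,\Omega_\ell(z))$-allowed paths;
\item for every $\ell$ and $z_0\in\C$ there is a finite set $\Omega$, each neighbourhood of which contains $\Omega_\ell(z)$ for all $z\in\cU$ close enough to $z_0$.
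\end{enumerate}
Near $z_*$, every formal solution with the same exponential factor is a multiple of $u$ by a series in $\hbar$.
\end{theorem}

\subsection{The Spectral Curve and its Periods}

Let $\cC\to\mathbb P^1$ be a compact Riemann surface on which all eigenvalues of $A(z,0)$ are single-valued. Write the distinct eigenvalues as $\lambda-\lambda_j$, with $\lambda_0=0$, and call the indices $j$ \emph{labels}. Let $\mathsf G$ be a meromorphic matrix on $\cC$ that puts $A(z,0)$ in Jordan form. Choose $\cP$ so large that on the preimage $\cC^\circ$ of $\C\setminus\cP$ the covering is unramified, $A$ is Borel-entire, $\mathsf G^{\pm1}$ and the eigenvalues are holomorphic, and $\lambda_i\neq\lambda_j$ for $i\neq j$. Setting $\phi=\mathsf G\psi$ gives the block system
\begin{equation}\label{e:block}
\psi_i'+\hbar^{-1}\lambda_i\psi_i=\sum_jM_{ij}\psi_j,\qquad M=\hbar^{-1}\mathsf N+B .
\end{equation}
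Here $B$ is Borel-entire on $\cC^\circ$, and $\mathsf N$ is constant, block diagonal and nilpotent. The block $\psi_0$ is a scalar, and $\mathsf N_{00}=0$. The leading coefficient of any power series solution lies in this block and solves a first order equation. This proves the last sentence of the theorem.

We fix a lift of $z_*$ that gives the chosen branch, and lift $z\in\cU$ along the segment $[z_*,z]$. The points of $\cC\setminus\cC^\circ$ are called punctures. Around each puncture $p$ fix a small punctured disc $B_p$, with a coordinate $\zeta$ such that $z-z(p)$, or $1/z$, is a power of $\zeta$. Two labels are \emph{equivalent at $p$} if $(\lambda_i-\lambda_j)dz$ is holomorphic at $p$.

Let $\varrho$ be a smooth positive function on $\C\setminus\cP$, equal to $|z-a|$ near $a\in\cP$ and to $|z|$ near infinity. Speeds and gradients $\nabla$ on $\cC^\circ$ refer to the complete metric $|dz|/\varrho$, whose ends are cylinders. Put $f_j=\varrho\lambda_j$. If $(\lambda_i-\lambda_j)dz$ has order $e$ at $p$, then $|f_i-f_j|$ is comparable to $|\zeta|^{e+1}$. It follows that, for some $K$,
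\begin{equation}\label{e:K}
|\nabla(f_i-f_j)|\le K|f_i-f_j|\quad\text{on }\cC^\circ .
\end{equation}
Moreover, for $i\neq j$, the function $|f_i-f_j|$ is bounded below outside the discs $B_p$ at which $i$ and $j$ are equivalent.

\begin{lemma}\label{l:periods}
There are finitely many constants $c_\kappa$, smooth maps $\vartheta^\kappa_j:\cC^\circ\to\mathbb R/\mathbb Z$ and smooth functions $G_j$, with $\vartheta_0^\kappa=0$ and $G_0=0$, such that
\begin{equation}\label{e:decomp}
\lambda_j\,dz=dG_j+\sum_\kappa c_\kappa\,d\vartheta_j^\kappa .
\end{equation}
On $B_p$ each $\vartheta_j^\kappa$ is an integer multiple of $\arg\zeta/2\pi$. If $i$ and $j$ are equivalent at $p$, then $\vartheta_i^\kappa=\vartheta_j^\kappa$ and $|G_i-G_j|\le C|f_i-f_j|$ on $B_p$.
\end{lemma}

\begin{proof}
Consider the tuples $(\eta_j)$ of classes in $H^1(\cC^\circ,\mathbb Q)$ such that $\eta_0=0$ and labels equivalent at $p$ have equal periods around $p$. They form a rational vector space whose complexification contains $([\lambda_jdz])$. Choose a basis of integral tuples, and represent it by circle-valued maps of the stated form on the discs. This gives \eqref{e:decomp}.

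If $i$ and $j$ are equivalent at $p$, then $d(G_i-G_j)=(\lambda_i-\lambda_j)dz$ on $B_p$. So $G_i-G_j$ has a limit at $p$, and these limits can be written as $g_{i,p}-g_{j,p}$ with $g_{0,p}=0$. Let $\chi_p$ be a cutoff function equal to $1$ on $B_p$ and to $0$ on the other discs. For $j\ne0$, subtract $g_{j,p}\chi_p$ from $G_j$. To compensate, add to the list, with coefficient $g_{j,p}$, the tuple whose only nonzero entry is $\chi_p\bmod1$ in position $j$. This tuple vanishes on all discs. Now the limits are zero, so $G_i-G_j=O(|\zeta|^{e+1})$.
\end{proof}

Let $\beta_j^\kappa$ be the function on $\cC^\circ$ whose value is the real linear form $w\mapsto d\vartheta_j^\kappa(\varrho w)$ on $\C$; tangent vectors are identified with their $dz$-components. It is bounded together with its gradient. Since $\beta_i^\kappa-\beta_j^\kappa$ vanishes wherever $|f_i-f_j|$ is small,
\begin{equation}\label{e:dom}
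|\beta_i^\kappa-\beta_j^\kappa|+|\nabla(\beta_i^\kappa-\beta_j^\kappa)|\le C|f_i-f_j| .
\end{equation}

We can now describe the singular sets. Let $\Omega^R(z)$ be the finite set of numbers
\[
G_j(z)-G_{j'}(z_*)+\sum_\kappa c_\kappa t_\kappa,\qquad |t_\kappa|\le R,\quad t_\kappa\equiv\vartheta_j^\kappa(z)-\vartheta_{j'}^\kappa(z_*)\bmod1,
\]
where $j,j'$ are arbitrary labels. It contains $0$. We will take
\begin{equation}\label{e:Omega}
\Omega_\ell(z)=\Omega^{R+1}(z)\cap\{|\xi|\le\ell\},\qquad R=C_0(\ell+1),
\end{equation}
with a constant $C_0$ that does not depend on $z$.

These sets satisfy property (2). Indeed, as $z\to z_0$ the lifts of $z$ accumulate at finitely many points of $\cC$. At a point of $\cC^\circ$ the claim follows by continuity. At a puncture $p$ there are two cases. If $j$ is equivalent to $0$, then $\vartheta_j^\kappa=0$ and $G_j\to0$. Otherwise $G_j$ is a meromorphic function plus a multiple of $\log|\zeta|$, and $|G_j|\to\infty$.

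\subsection{Labelled Paths}

A \emph{labelled path} is a Lipschitz path $\gamma:[0,2]\to\cC^\circ$ from $z_*$ to $z$, together with a step function $i(s)$. The latter takes values $i_0,\dots,i_k$ on the intervals cut out by $0=s_0\le s_1\le\dots\le s_{k+1}=2$. We put $z_l=\gamma(s_l)$, and define the action and the periods by
\[
S=\int_0^2\lambda_{i(s)}(\gamma)\,\gamma'\,ds,\qquad\Pi_\kappa=\int_0^2d\vartheta^\kappa_{i(s)}(\gamma')\,ds .
\]
Consider a variation $\dot\gamma=\varrho(\gamma)w(s)$ with $w(0)=w(2)=0$ and fixed labels. All the forms involved are closed, so
\begin{equation}\label{e:var}
\dot\Pi_\kappa=\int_0^2\big(\beta^\kappa_j(\gamma)w\big)'\big|_{j=i(s)}ds,\qquad\dot S=\int_0^2\big(f_j(\gamma)w\big)'\big|_{j=i(s)}ds=\int_0^2w'q\,ds,
\end{equation}
where
\[
q(s)=f_{i(s)}(\gamma(s))-\int_0^s(f_j\circ\gamma)'(t)\big|_{j=i(t)}\,dt .
\]
Note that $q$ is a step function, with jumps $(f_{i_l}-f_{i_{l-1}})(z_l)$.

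Let $2/h\ge2$ be an integer and let $\epsilon>0$. Cover $[0,2]$ by the windows $E_\nu=[(\nu-1)h,(\nu+1)h]$, for $1\le\nu<2/h$. Put $\varphi(u)=\bar u/\sqrt{|u|^2+\epsilon^2}$, and define
\[
D_\nu=\frac1{4h^2}\iint_{E_\nu\times E_\nu}|q(s)-q(t)|\,ds\,dt,\qquad w_\nu'(s)=\frac1{4h^2}\int_{E_\nu}\varphi\big(q(s)-q(t)\big)\,dt\quad(s\in E_\nu).
\]
Since $\varphi$ is odd, $w_\nu'$ has integral zero, and we take the primitive $w_\nu$ that vanishes outside $E_\nu$. Finally, let
\[
D=\sum_\nu D_\nu,\qquad w=\sum_\nu w_\nu,\qquad Q=\int_0^2w'q\,ds .
\]
The next lemma is the heart of the proof. It says that $D$ is small only near the singular set, and that $w$ changes the action at least as fast as it changes the periods.

\begin{lemma}\label{l:key}
There are constants $C,\delta_0>0$, independent of $k,h,\epsilon,R$ and $z$, such that every labelled path of speed at most $v=1/(4Kh)$ has the following properties.
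\begin{enumerate}
\item[(a)] If all $|\Pi_\kappa|\le R$, then $D\ge\min\{\delta_0,\,C^{-1}\operatorname{dist}(S,\Omega^{R+1}(z))\}$.
\item[(b)] We have $|w|\le2$ and $|w'|\le1/h$. The number $Q$ is real, and $Q\ge D/2-\epsilon/h$.
\item[(c)] Under the variation $cw$, with $c\in\C$, we have $|\dot\Pi_\kappa|\le C|c|D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that each window has a label $j_\nu$ with
\begin{equation}\label{e:window}
e_\nu:=\frac1{2h}\int_{E_\nu}|f_{i(s)}-f_{j_\nu}|(\gamma(s))\,ds\le2D_\nu .
\end{equation}
Choose $s_*\in E_\nu$ such that the mean of $|q-q(s_*)|$ over $E_\nu$ is at most $D_\nu$, and let $j_\nu=i(s_*)$. Then
\[
q(s)-q(s_*)=(f_{i(s)}-f_{j_\nu})(\gamma(s))-\int_{s_*}^s\big((f_j-f_{j_\nu})\circ\gamma\big)'(t)\big|_{j=i(t)}\,dt .
\]
By \eqref{e:K} the last integral is at most $Kv\cdot2he_\nu=e_\nu/2$ in modulus. Averaging gives $e_\nu\le D_\nu+e_\nu/2$, which is \eqref{e:window}.

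(a) Relabel the path by $\tilde\imath(s)=j_\nu$, where $\nu h$ is the window centre nearest to $s$. By \eqref{e:window} and \eqref{e:dom}, the new action $\tilde S$ and periods $\tilde\Pi_\kappa$ differ from the old ones by at most $CD$. The new label can switch only at the midpoints of the overlaps $E_\nu\cap E_{\nu+1}$. On such an overlap $|f_{j_\nu}-f_{j_{\nu+1}}|\circ\gamma$ varies by a factor of at most $e^{1/4}$, by \eqref{e:K}, and its mean is at most $2(e_\nu+e_{\nu+1})$. So the sum of its values at the switching points is at most $CD$.

Suppose that $D\le\delta_0$, with $\delta_0$ small. Then every switch between distinct labels occurs in a disc $B_p$ at which they are equivalent. The maps $\vartheta^\kappa$ agree there, so $\tilde\Pi_\kappa\equiv\vartheta^\kappa_j(z)-\vartheta^\kappa_{j'}(z_*)\bmod1$, where $j'$ and $j$ are the first and last new labels. Also $|\tilde\Pi_\kappa|\le R+1$. By \eqref{e:decomp},
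\[
\tilde S=G_j(z)-G_{j'}(z_*)+\sum_\kappa c_\kappa\tilde\Pi_\kappa+\sum_\nu(G_{j_\nu}-G_{j_{\nu+1}})\big(\gamma((\nu+\tfrac12)h)\big).
\]
The last sum is at most $CD$ by Lemma \ref{l:periods}. Hence $\operatorname{dist}(S,\Omega^{R+1}(z))\le CD$.

(b) We have $|w'_\nu|\le1/(2h)$ and $|w_\nu|\le1$, and at most two windows overlap. Symmetrizing in $s$ and $t$, and using $u\varphi(u)\ge|u|-\epsilon$, we get
\[
\int w_\nu'q\,ds=\frac1{8h^2}\iint\varphi\big(q(s)-q(t)\big)\big(q(s)-q(t)\big)\,ds\,dt\ge\tfrac12(D_\nu-\epsilon).
\]
Now sum over the fewer than $2/h$ windows.

(c) In \eqref{e:var} for the variation $cw_\nu$ we may replace $\beta_j^\kappa$ by $\beta_j^\kappa-\beta_{j_\nu}^\kappa$, because the subtracted term is a total derivative. By \eqref{e:dom} the integrand is then at most $C|c|\,|f_{i(s)}-f_{j_\nu}|/h$. Apply \eqref{e:window} and sum over $\nu$.
\end{proof}

\subsection{Iterated Integrals}

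Fix a sequence of labels $\bi=(i_0,\dots,i_k)$ with $i_0=0$, and let $k_1$ be the number of its nonzero entries. Consider the $k$-dimensional polytope of durations $\sigma_0,\dots,\sigma_k\ge0$ with
\[
\sum_{i_l=0}\sigma_l=1,\qquad\sum_{i_l\neq0}\sigma_l\le1 .
\]
Each point of it defines a step function $i(s)$ on an interval $[0,T]$, with $T\le2$. We attach to it a path from $z_*$ to $z$ that has velocity $\xi/\lambda_{i(s)}$ where the label is nonzero, and constant velocity elsewhere:
\begin{equation}\label{e:initial}
\gamma(s)=z_*+J(s)+\big(z-z_*-J(T)\big)\int_0^s\mathbf 1_{i=0},\qquad J(s)=\xi\int_0^s\frac{\mathbf 1_{i\neq0}}{\lambda_i(\gamma)} .
\end{equation}
For small $\xi$ this equation is a contraction in the supremum norm near its solution at $\xi=0$. The size of the disc in $\xi$ is independent of $\bi$ and $\sigma$, and locally uniform in $z\in\cU$. The action is $S=\xi\sum_{i_l\neq0}\sigma_l$.

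The points $(z_1,\dots,z_k)$ depend holomorphically on $(z,\xi)$ and smoothly on $\sigma$, so they sweep out a $k$-chain. For $b$ holomorphic on $(\cC^\circ)^k$, let $U_\bi[b](z,\xi)$ be the integral over this chain of
\[
\omega=b\,dz_1\wedge\dots\wedge dz_k .
\]
For $k=0$ this means $U_\bi[b]=b$.

\begin{lemma}\label{l:stokes}
We have $U_\bi[b]=O(\xi^{k_1})$. The polytopes can be oriented so that, for $k\ge1$ and $\bi'=(i_0,\dots,i_{k-1})$,
\[
\big(\partial_z+\lambda_{i_k}(z)\partial_\xi\big)U_\bi[b]=U_{\bi'}\big[b|_{z_k=z}\big].
\]
\end{lemma}

\begin{proof}
Use the increments $z_{l+1}-z_l$, for $1\le l\le k$, as coordinates. Those with $i_l\neq0$ are divisible by $\xi$, which gives the first claim.

Since $\omega$ is closed, the derivative of $U_\bi[b]$ is the flux of $\omega$ through the faces of the chain. A face that moves inside a fixed complex hypersurface contributes nothing. The face $\sigma_l=0$ with $l<k$ lies in $\{z_l=z_{l+1}\}$. The face $\sum_{i_l\neq0}\sigma_l=1$ lies in $\{S=\xi\}$, which is fixed by the given derivative because $\partial_zS=\lambda_{i_k}(z)$. There remains the face $\sigma_k=0$. It is the chain of $\bi'$, placed in the hyperplane $z_k=z$, and it contributes $\pm U_{\bi'}[b|_{z_k=z}]$. We choose the orientations inductively so that the sign is positive.
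\end{proof}

\begin{proposition}\label{p:cont}
Let $z\in\cU$, and let $\Gamma$ be a smooth immersed $(\ell,\Omega_\ell(z))$-allowed path. There are a neighbourhood of $\Gamma$, a compact set $\mathcal K\subset\cC^\circ$ and a constant $C$, all independent of $\bi$ and $b$, such that $U_\bi[b]$ continues to this neighbourhood and
\begin{equation}\label{e:bound}
|U_\bi[b]|\le\frac{C^{k+1}}{k!}\sup_{\mathcal K^k}|b| .
\end{equation}
The same bound holds near $\xi=0$, locally uniformly in $z$.
\end{proposition}

\begin{proof}
If $k_1=0$, then $U_\bi[b]$ is an integral over a simplex that does not depend on $\xi$, and the claim is clear. Otherwise let $\Theta$ be the face $\sum_{i_l\neq0}\sigma_l=1$. It parametrizes labelled paths on $[0,2]$ with $S=\xi$. They satisfy $|\Pi_\kappa|\le C|\xi|$, by \eqref{e:dom} with $j=0$. Rescaling the nonzero durations is the same as rescaling $\xi$. So the chain of $U_\bi$ is swept out by these paths as the action runs from $0$ to $\xi$.

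\emph{Step 1: deformation.} Choose $t_0>0$ such that $\Gamma([0,2t_0])$ lies in the disc where \eqref{e:initial} is solved. Prolong $\Gamma$ slightly, and thicken its part $t\ge t_0$ to a thin immersed strip of parallel curves $\xi(t,\tau)$. The strip stays at a distance $\eta>0$ from $\Omega^{R+1}(z)$. Put $\delta=\min\{\delta_0,\eta/C\}$, with the constants of Lemma \ref{l:key}.

For $t\le2t_0$ we keep the paths \eqref{e:initial}. For $t\ge2t_0$ we fix $\tau$ and the labels, and deform each path by
\begin{equation}\label{e:flow}
\dot\gamma=\varrho(\gamma)\,cw,\qquad c=\dot\xi/Q .
\end{equation}
Here $h$ is chosen so that all initial speeds are at most $v/2$, and $\epsilon=\delta h/4$. Since $w$ depends only on the jumps of $q$, this is a smooth differential equation for $z_1,\dots,z_k$, and the other points of the path are carried along. By \eqref{e:var} it preserves the relation $S=\xi$.

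As long as the speed is at most $v$ and all $|\Pi_\kappa|\le R$, Lemma \ref{l:key} gives
\[
D\ge\delta,\qquad Q\ge D/4,\qquad|\dot\Pi_\kappa|\le4C|\dot\xi| .
\]
The last constant does not depend on $\delta$, $h$ or $z$. So the bound $R$ is never reached if $C_0$ in \eqref{e:Omega} is large enough. As for the speed, the Euclidean gradient of $\varrho$ is bounded, and therefore
\[
\big|\partial_t\big(\gamma'/\varrho(\gamma)\big)\big|\le|c|\big(|w'|+2v|w|\sup|d\varrho|\big)\le C'v|\dot\xi|/\delta,
\]
with $C'$ independent of $h$. Thus the speed stays at most $v$ while $\xi$ travels a distance $\delta/(2C')$. We then halve $h$, which doubles $v$, and continue. After finitely many steps, at times that can be chosen independently of $\bi$, $\sigma$ and $\tau$, the whole strip is covered. All paths have bounded speed, so they lie in one compact set $\mathcal K$.

\emph{Step 2: the Jacobian.} Define the distance between two nearby labelled paths as the $W^{1,1}$ distance of their $z$-coordinates, plus the measure of the set where their labels differ. On paths of bounded speed $q$ is bounded, and as an element of $L^1$ it is Lipschitz for this distance. The function $\varphi$ is Lipschitz and $Q\ge\delta/4$. Hence $w$, $Q$ and the right-hand side of \eqref{e:flow} are Lipschitz, with $w$ and $\dot\gamma$ measured in $W^{1,1}$, and the constants do not involve $k$. The solution of \eqref{e:initial} is likewise Lipschitz in $\xi$ and in the label function. By Gronwall's inequality, $\gamma\in W^{1,1}$ is locally Lipschitz in $(t,\tau)$ and in the label function, uniformly in $\bi$.

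The face $\Theta$ is the section of $\{0\le s_1\le\dots\le s_k\le2\}$ by a hyperplane whose equation has coefficients $0,\pm1$. So $k-1$ of the $s_l$ serve as coordinates on it, and its volume is at most $2^{k-1}/(k-1)!$. Changing one coordinate moves at most two of the $s_l$, by the same amount. Consequently, each partial derivative $\partial$ with respect to $t$, $\tau$ or one of these coordinates satisfies
\[
\sum_{l=1}^k|\partial(z_l-z_{l-1})|\le C .
\]
A determinant is at most the product of the $\ell^1$ norms of its columns. So all coefficients of the pullback of $dz_1\wedge\dots\wedge dz_k$ are at most $C^k$. The same argument applies to the paths \eqref{e:initial} on the initial disc.

\emph{Step 3: holomorphy.} We have constructed a Lipschitz map $X$ from the product of the strip and $\Theta$ to the $k$-th power of the universal cover of $\cC^\circ$. On the latter $S$ is a holomorphic function, and $S\circ X=\xi$. Let $\chi=\int_\Theta X^*\omega$, a bounded one-form on the strip. The boundary of $\Theta$ is mapped into the hypersurfaces $\{z_l=z_{l+1}\}$, on which $\omega$ vanishes. By Stokes' theorem $\chi$ is closed as a current. Moreover $dS\wedge\omega=0$ gives $d\xi\wedge\chi=0$. A closed form of type $(1,0)$ is holomorphic. For $t<2t_0$ we have $\chi=\pm dU_\bi[b]$, so $\chi$ provides the continuation, and Step 2 gives \eqref{e:bound}.
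\end{proof}

\subsection{Summation of the Series}

\begin{proof}[Proof of Theorem \ref{t:wkb}]
For each $\bi$, insert $M=\hbar^{-1}\mathsf N+B$ into the product
\[
M_{i_ki_{k-1}}(z_k)\cdots M_{i_1i_0}(z_1).
\]
This gives at most $2^k$ nonzero terms $\hbar^{-r}\sum_{p\ge0}\hbar^pb_p$, where $r$ counts the factors $\mathsf N$. To each term we attach the function
\begin{equation}\label{e:term}
\partial_\xi^r\sum_{p\ge0}\partial_\xi^{-p}U_\bi[b_p].
\end{equation}
Let $\hat\psi_j$ be the sum of these functions over all terms and all $\bi$ that end with $j$.

We first prove convergence. If $s$ is the size of $A$, then $\mathsf N^s=0$, so $r\le k-\lfloor k/s\rfloor$. Since $B$ is Borel-entire, for every $\rho$ we have $\sup_{\mathcal K^k}|b_p|\le C_\rho^kp!\rho^{-p}$. On a thin neighbourhood of $\Gamma$ the operator $\partial_\xi^{-p}$ has norm at most $(\ell+1)^p/p!$. Take $\rho=2(\ell+1)$. By \eqref{e:bound} and Cauchy's inequality, \eqref{e:term} is at most $C^{k+1}r!/k!$ on a smaller neighbourhood. The number of terms is exponential in $k$, and
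\[
\sum_kC^k\,\frac{(k-\lfloor k/s\rfloor)!}{k!}<\infty\qquad\text{for every }C .
\]
So $\hat\psi$ is holomorphic near $\cU\times\{0\}$, and continues along $\Gamma$.

Any allowed path can be approximated by smooth immersed ones. Prolonging these by short segments bounds the radii of convergence from below, so $\hat\psi$ continues along all allowed paths.

It remains to check the equation. A factor $\mathsf N$ can only stand between two equal nonzero labels, so $r<k_1$ whenever $k_1>0$. By Lemma \ref{l:stokes}, \eqref{e:term} is then the Borel transform of a series divisible by $\hbar$, and $\partial_\xi$ acts on it as division by $\hbar$. Summing the identity of Lemma \ref{l:stokes} over all terms shows that $\psi$ solves \eqref{e:block}. Only the sequences with $k_1=0$ contribute at $\hbar=0$, and they give $\psi_0(z,0)=\exp\int_{z_*}^zB_{00}(z',0)\,dz'\neq0$. Thus $\phi=\mathsf G\psi$ has all the required properties.
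\end{proof}

\section{From Airy Structures to Linear Systems}\label{s:red}

We now prove Theorem \ref{t:main}(b). If $n=0$ we add an even variable with $L=\hbar\partial$, so we may assume $n\ge1$.

\subsection{Matrix Form of the Constraints}

Rescale $\theta\mapsto\sqrt\hbar\,\theta$, and let $S_0=F_{0,\emptyset}$. Then $Z=e^{S_0/\hbar}a$, where
\begin{equation}\label{e:a}
a=\exp\Big(\frac{F_\emptyset-S_0}\hbar+\sum_{I\neq\emptyset}\hbar^{|I|/2-1}F_I\theta^I\Big)
\end{equation}
is Gevrey-1 on $\Delta$ by part (a). We regard $Z$ as a vector with $N$ components $Z_I$ in $\cM=e^{S_0/\hbar}\cO[[\hbar]]$, where $\cO$ is the ring of germs at $x=0$. Note that $Z_\emptyset(0)=1$. After dividing the odd constraints by $\sqrt\hbar$, the system becomes
\begin{equation}\label{e:matrix}
\big(H_j(x,\hbar\partial)+\hbar\,(\cdots)\big)Z=0,\qquad\big(\partial/\partial\theta_\alpha+(\cdots)\big)Z=0\qquad(\alpha\ge1).
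\end{equation}
The dots are matrices of polynomials in $x,\hbar\partial,\hbar$. In the second equation they have no constant term. In particular $H_j(x,dS_0)=0$.

Let $\cD$ be the algebra of polynomials in $x$ and $\hbar\partial$ with coefficients in $\C\{\hbar\}$, and let $e_I$ be the basis of $\cD^N$. Let $\mathfrak a$ be the kernel of the map $\cD^N\to\cM$, $e_I\mapsto Z_I$. Let $\mathfrak l\subseteq\mathfrak a$ be generated by the rows of \eqref{e:matrix}. A superscript $\cl$ denotes the image in $\C[x,y]^N$, and we put $M^\cl=\C[x,y]^N/\mathfrak l^\cl$. This module is annihilated by the $H_j$.

\begin{lemma}\label{l:local}
\begin{enumerate}
\item After shrinking $\Delta$, the following holds at each point $(x,dS_0(x))$ with $x\in\Delta$: the matrix $\partial H/\partial y$ is invertible, and $M^\cl$ is locally generated by $e_\emptyset$.
\item Let $X_j=\hbar^{-1}h_j(x,\hbar\partial)+Y_j$, for $j\le n$, where $Y_j$ is a matrix operator with coefficients in $\C[[\hbar]]$. Suppose that the $h_j$ are scalar, that $h_j(x,dS_0)=0$, and that the vectors $\partial_yh_j(0,0)$ are independent. If $v\in\cM^N[\hbar^{-1}]$ is nonzero, then some $X_1^{\beta_1}\cdots X_n^{\beta_n}v$ is nonzero at $x=0$.
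\item Every solution of \eqref{e:matrix} in $\cM^N[\hbar^{-1}]$ is a $\C((\hbar))$-multiple of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At the origin $\partial H/\partial y$ is the identity. Every nonempty $I$ contains some $\alpha\ge1$, so the odd equations kill $e_I$ in the fibre of $M^\cl$ at the origin. Apply Nakayama's lemma.

(2) The $X_j$ preserve $\cM^N$. Modulo $\hbar$ they act as the vector fields $\partial_yh_j(x,dS_0)\cdot\partial$ plus matrices of functions, and these vector fields form a frame at $0$. Let $b$ be the leading coefficient of $v$. It suffices to take a suitable $\beta$ with $|\beta|$ equal to the order of vanishing of $b$.

(3) Subtracting a multiple of $Z$, we may assume $v_\emptyset(0)=0$. Suppose that $v\neq0$. The proof of (2), with $X_j=\hbar^{-1}L_j$, shows that $b(0)\neq0$. But $b_\emptyset(0)=0$, and the odd equations give $b_I(0)=0$ for $I\neq\emptyset$.
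\end{proof}

\begin{definition}
The structure has \emph{finite rank} if $E=\C(x)\otimes_{\C[x]}\big(\C[x,y]^N/\mathfrak a^\cl\big)$ is finite-dimensional over $\C(x)$.
\end{definition}

If $\dim\Sigma=n$, then the projection of $\Sigma$ to the $x$-space has finite generic fibre. So $\C(x)[y]/(H_1,\dots,H_n)$ is finite-dimensional, and the structure has finite rank.

\subsection{Quadratic Structures}

For quadratic structures $\Sigma$ may have components of larger dimension, so we need relations that do not lie in $\mathfrak l$. We first find them over $\C((\hbar))$, and then use the following lemma to make their coefficients convergent.

\begin{lemma}\label{l:descent}
Let $\mathsf d$ be a derivation of the field $\C((\hbar))$ that vanishes on $\C(\hbar)$. Let $P$ be a scalar polynomial in $x,\hbar\partial$ with coefficients in $\C((\hbar))$, and let $\mathsf dP$ be obtained by applying $\mathsf d$ to its coefficients. If $PZ=0$, then $(\mathsf dP)Z=0$.
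\end{lemma}

\begin{proof}
In this proof $\cD,\mathfrak a,\mathfrak l$ are taken over $\C[[\hbar]]$. The ring $\cD$ is Noetherian, so $M'=\mathfrak a/\mathfrak l$ is finitely generated. The module $\cD^N/\mathfrak a\subseteq\cM$ has no $\hbar$-torsion. Hence $M'/\hbar M'$ embeds into $M^\cl$, and it lies in the kernel of the map $M^\cl\to\cM/\hbar\cM=\cO$.

Localize at the origin. By Lemma \ref{l:local}(1), $M^\cl$ becomes a quotient of the local ring of $\Sigma$, with generator $e_\emptyset$. This local ring embeds into $\cO$ by $y\mapsto dS_0$, and $e_\emptyset$ is sent to a unit. So $M^\cl\to\cO$ becomes injective, and $M'/\hbar M'$ becomes zero.

It follows that every $\cD$-linear map $M'\to\cM[\hbar^{-1}]$ vanishes. Otherwise we could rescale it to obtain a nonzero map $M'/\hbar M'\to\cO$. This is impossible, because polynomials that do not vanish at the origin act invertibly on $\cO$.

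Now $(P_I)\mapsto\sum_I(\mathsf dP_I)Z_I$ is $\cD$-linear on $\mathfrak a$, by the Leibniz rule. It kills the generators of $\mathfrak l$, whose coefficients lie in $\C[\hbar]$. So it vanishes on $\mathfrak a$. Apply this to $\hbar^pPe_I$ with $p$ large.
\end{proof}

\begin{proposition}\label{p:quad}
Every finite-dimensional quadratic structure has finite rank.
\end{proposition}

\begin{proof}
Let $\mathfrak q$ be the Lie superalgebra of operators $\hbar^{-1}P$, where $P$ has degree at most two in $x_a,\hbar\partial_a,\hbar$. Let $\mathfrak s\subseteq\mathfrak q$ be the annihilator of $Z$. It is a subalgebra containing the $\hbar^{-1}L_i$. The algebraic group of even affine symplectic substitutions acts on $\mathfrak q$, and its Lie algebra is the even part of $\mathfrak q$ modulo $1$ and $\hbar^{-1}$. The stabilizer of $\mathfrak s$ is an algebraic subgroup. Its Lie algebra is therefore spanned by generators of algebraic subgroups isomorphic to $\C$ or $\C^\times$.

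After the rescaling of $\theta$, an even element of $\mathfrak q$ is $\hbar^{-1}h(x,\hbar\partial)$ plus a constant matrix. The elements $\hbar^{-1}L_j$, for $j\le n$, normalize $\mathfrak s$, and their vectors $\partial_yh(0,0)$ span $\C^n$. So we can choose even $X_1,\dots,X_n\in\mathfrak q$ that normalize $\mathfrak s$, have independent vectors $\partial_yh_j(0,0)$, and generate such algebraic subgroups. Each $X_jZ$ is annihilated by $\mathfrak s$, so $X_jZ=c_j(\hbar)Z$ by Lemma \ref{l:local}(3). Replace $X_j$ by $X_j-c_j$. Then $X_jZ=0$, and Lemma \ref{l:local}(2) applies.

By that lemma, the $\C((\hbar))$-linear map
\[
v\longmapsto\big(e^{t_1X_1}\cdots e^{t_nX_n}v\big)\big|_{x=0}\in\C((\hbar))^N[[t]]
\]
is injective. Let $P$ be a scalar polynomial of degree at most $d$ in $x,\hbar\partial$. Since $X_jZ=0$, the image of $PZ$ is
\[
\big((e^{t_1\operatorname{ad}X_1}\cdots e^{t_n\operatorname{ad}X_n}P)Z\big)\big|_{x=0}.
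\]
Each $e^{t_j\operatorname{ad}X_j}$ is an affine substitution, whose coefficients are polynomials in $t_j$ or Laurent polynomials in $e^{t_j}$. The image is thus a Laurent polynomial of degree $O(d)$ in $n$ variables. Hence the vectors $PZ$ span a space of dimension $O(d^n)$ over $\C((\hbar))$.

For fixed $j$ there are $\binom{d+n+1}{n+1}$ monomials $x^\mu(\hbar\partial_j)^p$ of degree at most $d$. For large $d$, some nonzero combination $P_j$ of them therefore annihilates $Z$. Choose $P_j$ with the fewest monomials, and with one coefficient equal to $1$. By Lemma \ref{l:descent} and minimality, $\mathsf dP_j=0$ for every $\mathsf d$. In characteristic zero this means that the coefficients of $P_j$ are algebraic over $\C(\hbar)$, and algebraic series converge. After multiplication by a power of $\hbar$, the operator $P_j$ lies in $\cD$ and has a nonzero classical limit in $\C[x,y_j]$. These $n$ polynomials annihilate $E$, so $E$ is finite-dimensional.
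\end{proof}

\subsection{The Associated Connection}

\begin{lemma}\label{l:conn}
Suppose that the structure has finite rank. There are a nonempty Zariski open set $U\subseteq\C^n$, a vector $u$ whose entries have the form $(\hbar\partial)^\beta Z_I$, and matrices $A_1,\dots,A_n,Y$ that are Borel-entire on $U$, such that
\[
\hbar\partial_ju=A_ju,\qquad Z=Yu\qquad\text{on }\Delta\cap U .
\]
The matrices $A_j(x,0)$ are rational and commute. For generic $x\in\Delta$, their joint eigenvalue $dS_0(x)$ has multiplicity one.
\end{lemma}

\begin{proof}
Choose a basis of $E$ consisting of monomials $y^\beta e_I$, and let $u$ have the corresponding entries $(\hbar\partial)^\beta Z_I$. Express $e_I$, and $y_j$ times each basis vector, in this basis, and lift these relations to $\mathfrak a$. On a suitable $U$ we obtain
\[
\hbar\partial_ju=A_j^0u+\hbar R_jZ,\qquad Z=Y^0u+\hbar R_0Z .
\]
Here $A_j^0$ and $Y^0$ are rational, and $A^0_j$ represents multiplication by $y_j$ on $E$. The $R_j$ are matrix polynomials in $\hbar\partial$, with coefficients in $\C\{\hbar\}\otimes\C[U]$.

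For unknown matrices $A_j$, put $\nabla_jW=\hbar\partial_jW+WA_j$. Let $R^\nabla$ be obtained from $R$ by replacing $(\hbar\partial)^\beta$ with $\nabla_1^{\beta_1}\cdots\nabla_n^{\beta_n}$. The equations
\begin{equation}\label{e:fixed}
A_j=A_j^0+\hbar R_j^\nabla Y,\qquad Y=Y^0+\hbar R_0^\nabla Y
\end{equation}
have a unique formal solution, with coefficients regular on $U$. Consider the errors $\hbar\partial_ju-A_ju$ and $Z-Yu$. We have
\[
\hbar\partial_j(Wu)=(\nabla_jW)u+W(\hbar\partial_ju-A_ju).
\]
So each error equals $\hbar$ times a combination of $\hbar\partial$-derivatives of the errors. They are thus divisible by every power of $\hbar$, and vanish.

To see that the solution is Borel-entire, use the algebra $\mathcal A_{r,\rho}$ centred at any point of $U$, with $r$ small and $\rho$ arbitrary. By \eqref{e:norms}, the system \eqref{e:fixed} reads $W=W^0+\hbar\Phi(W)$, where $\Phi$ is a polynomial map built from bounded $\C[\hbar]$-multilinear operations. By the implicit function theorem, $W=W^0+\varepsilon\Phi(W)$ has a solution $\sum\varepsilon^kW^{(k)}$ with $\|W^{(k)}\|\le C^{k+1}$. Since $\|\hbar^k\|=\rho^k/k!$, the series $\sum\hbar^kW^{(k)}$ converges in $\mathcal A_{r,\rho}$, and it solves \eqref{e:fixed}. This holds for every $\rho$, as required.

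Finally, the leading coefficient of $u$ is nonzero because $Z=Yu$, and it is a joint eigenvector with eigenvalue $dS_0(x)$. For generic $x$, the fibre of $E$ is a quotient of the fibre of $M^\cl$. By Lemma \ref{l:local}(1), the localization of the latter at $y=dS_0(x)$ has dimension at most one.
\end{proof}

\subsection{Proof of Resurgence}

The origin, where $F$ is normalized, need not belong to $U$. We reach it with the following form of Hartogs' lemma.

\begin{lemma}\label{l:hartogs}
Let $B$ be a disc, and let $f(z,\xi)$ be holomorphic near $B\times\{\xi_1\}$. Suppose that for almost every $z$ its Taylor series at $\xi_1$ has radius of convergence at least $\epsilon$. Then $f$ extends holomorphically to $B\times\{|\xi-\xi_1|<\epsilon\}$.
\end{lemma}

\begin{proof}
Let $c_p(z)$ be the Taylor coefficients. The functions $p^{-1}\log|c_p|$ are subharmonic and locally uniformly bounded above, and their upper limit is at most $-\log\epsilon$ almost everywhere. By Fatou's lemma and the mean value inequality, the same bound holds locally uniformly.
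\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(b)]
Under either hypothesis the structure has finite rank. Fix $x\in\Delta$, and consider the curve
\[
X(z)=zx+z(1-z)(v_0+zv_1),
\]
with $v_0,v_1\in\C^n$ small and generic. It maps a convex neighbourhood $\mathcal N$ of $[0,1]$ into $\Delta$. The pair $(X(\frac12),X'(\frac12))$ is generic. So only finitely many $z$ are mapped outside $U$, and $(S_0\circ X)'$ is generically a simple eigenvalue of $A(z,0)$, where $A=\sum_jX_j'\,A_j\circ X$.

Apply Theorem \ref{t:wkb} to $A$, with $z_*\in\mathcal N\setminus\cP$. We may assume that $\cP$ contains the points mapped outside $U$. By the uniqueness statement,
\[
\phi=\kappa(\hbar)\,\big(e^{-S_0/\hbar}u\big)\circ X
\]
near $z_*$, for an invertible series $\kappa$. This series is Gevrey-1, being a quotient of Gevrey-1 series. The identity extends to the star-shaped set $\mathcal N\cap\cU$, which has full measure in $\mathcal N$.

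Fix $\beta$ and $I$, and let
\[
f=\kappa\,\big(e^{-S_0/\hbar}(\hbar\partial)^\beta Z_I\big)\circ X .
\]
It is Gevrey-1 on all of $\mathcal N$. By Lemma \ref{l:conn}, on $\mathcal N\cap\cU$ it is a combination of the entries of $\phi$ with Borel-entire coefficients. So for almost every $z\in\mathcal N$, the germ $\hat f(z,\cdot)$ continues along all $(\ell+1,\Omega_{\ell+1}(z))$-allowed paths.

Let $z_0\in\{0,1\}$, and let $\Omega\ni0$ be the finite set given by Theorem \ref{t:wkb}(2) for the length $\ell+1$. Let $\Gamma$ be an $(\ell,\Omega)$-allowed path. Choose $t_0>0$ such that $\hat f$ is holomorphic on $B\times B'$, where $B$ is a disc around $z_0$ and $B'$ is a disc around $0$ containing $\Gamma([0,t_0])$. Choose $\epsilon<\frac12$ such that $\Gamma([t_0,1])$ is at a distance greater than $2\epsilon$ from $\Omega$. Shrink $B$ so that $\Omega_{\ell+1}(z)$ lies within $\epsilon$ of $\Omega$ for all $z\in B\cap\cU$.

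For such $z$ we can perturb $\Gamma|_{[0,t_0]}$ inside $B'$ to avoid $\Omega_{\ell+1}(z)$. Hence $\hat f(z,\cdot)$ continues along $\Gamma$, with radius of convergence at least $\epsilon$ at each $\Gamma(t)$, $t\ge t_0$. Applying Lemma \ref{l:hartogs} finitely many times along $\Gamma$, we find that $\hat f(z_0,\cdot)$ continues along $\Gamma$. So $f(z_0,\hbar)$ is resurgent.

The choice $z_0=0$, $\beta=0$, $I=\emptyset$ shows that $\kappa$ is resurgent. Now take $z_0=1$ and use Theorem \ref{t:KS} to divide by $\kappa$. We find that all $e^{-S_0/\hbar}(\hbar\partial)^\beta Z_I$ are resurgent at $x$. By induction on $|\beta|$, so are all derivatives of the components of $a$. By \eqref{e:a} and Theorem \ref{t:KS}, the same holds for the $\partial^\beta F_I$.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Finite-Dimensional Examples}

Our first example proves the last assertion of Theorem \ref{t:main}.

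\begin{example}\label{x:cubic}
Let $n=2$, and put
\[
f=1+x_1+x_2,\qquad\mathsf v=(1+x_1)\partial_1+(1+\mathrm i)x_2\partial_2,\qquad T=f+\hbar\mathsf v,\qquad L_j=\hbar\partial_j\circ T .
\]
These operators have order three and linear part $\hbar\partial_j$. They form an Airy structure, because
\[
[L_1,L_2]=[\hbar\partial_1,T]L_2-[\hbar\partial_2,T]L_1\in\hbar\mathfrak L .
\]
The partition function is $Z=W(x)/W(0)$, where $W=T^{-1}1=\sum_k(-\hbar f^{-1}\mathsf v)^kf^{-1}$. Thus $\hat W$ is the function $1/f$ evaluated along the flow of $-\mathsf v/f$. In terms of the flow time $t$ of $-\mathsf v$, this reads
\[
\hat W\big(x,S(t)\big)=\frac1{S'(t)},\qquad S'(t)=(1+x_1)e^{-t}+x_2e^{-(1+\mathrm i)t},\qquad S(0)=0 .
\]
At $x=0$ we get $\hat W=1/(1-\xi)$, so $W(0)=\sum g!\,\hbar^g$ is resurgent.

Now let $x$ be small with $x_2\neq0$. Then $S'$ vanishes at a sequence of points $t_k=t_0+2\pi k$, and the values
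\[
S(t_k)=S(+\infty)-\frac{\mathrm i}{1+\mathrm i}(1+x_1)e^{-t_k}
\]
are pairwise distinct. Since $S'$ decays exponentially in horizontal strips, each $t_k$ with $k\ge0$ can be joined to $0$ by a path with $\int|S'||dt|<\ell$, where $\ell$ does not depend on $k$.

Suppose that $\hat W(x,\cdot)$ continued along all $(\ell,\Omega)$-allowed paths, for some finite $\Omega$. Choose $k$ with $S(t_k)\notin\Omega$. Perturb the path so that, apart from its endpoints, it avoids the discrete set $S^{-1}(\Omega)\cup\{S'=0\}$. Its image under $S$ is allowed, yet $\hat W=1/S'$ is unbounded along it. This is a contradiction. So $W(x)$ is not resurgent, and by Theorem \ref{t:KS} neither is $F(x)=\hbar\log(W(x)/W(0))$.

The equation $TW=1$ also gives $\partial_1F(0)=1/W(0)-1$. Hence $g!$ in Theorem \ref{t:main}(a) cannot be replaced by a smaller power of $g!$.
\end{example}

The failure can be much worse than an accumulation of singularities.

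\begin{example}
Let $n=3$, and let $\mathsf v$ be Ramanujan's vector field
\[
\mathsf v=\tfrac1{12}(x_1^2-x_2)\partial_1+\tfrac13(x_1x_2-x_3)\partial_2+\tfrac12(x_1x_3-x_2^2)\partial_3 .
\]
Put $L_j=\big((1+x_1)\hbar\partial_j-\hbar\delta_{j1}\big)\circ(1-\hbar\mathsf v)$. The ideal $\mathfrak L$ is conjugate to the one generated by the $\hbar\partial_j$, by the invertible element $(1+x_1)^{-1}(1-\hbar\mathsf v)$. So this is an Airy structure, and $Z=\sum_k\hbar^k\mathsf v^k(1+x_1)$. The Eisenstein series $(E_2,E_4,E_6)$ form an integral curve of $\mathsf v$, with time $2\pi\mathrm i\tau$. At $x=(\epsilon E_2(\tau),\epsilon^2E_4(\tau),\epsilon^3E_6(\tau))$ we therefore have
\[
\hat Z=1+\epsilon E_2\big(\tau+\epsilon\xi/2\pi\mathrm i\big),
\]
which has a line as its natural boundary.
\end{example}

\subsection{Infinite Order and Infinite Dimension}

Neither finiteness assumption in Theorem \ref{t:main} can be dropped, even for part (a).

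\begin{example}
For any $c\in\hbar\,\C[[\hbar]]$, the operator $\hbar\partial_x-c(\hbar)$ is an Airy structure, in general of infinite order. Its free energy is $c(\hbar)x$.
\end{example}

\begin{example}
Take even variables $t,x_1,x_2,\dots$ and arbitrary constants $c_k$. The commuting operators
\[
\hbar\partial_1-\hbar,\qquad\hbar\partial_{k+1}-\hbar^2\partial_1\partial_k\quad(k\ge1),\qquad\hbar\partial_t-\sum_{k\ge1}c_k\hbar^2\partial_1\partial_k
\]
form a quadratic Airy structure in the sense of \cite{BCHORS}. Its free energy is $\sum_k\hbar^kx_k+t\sum_kc_k\hbar^{k+1}$, so the coefficient of $t$ is an arbitrary series divisible by $\hbar^2$.
\end{example}

\section{Conclusion and Open Questions}\label{s:concl}

We have shown that the free energy of a finite-dimensional super quantum Airy structure of finite order is Gevrey-1, and we have determined the orders and dimensions in which it is always resurgent. The following questions remain.

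\begin{itemize}
\item Is the free energy of a quadratic structure Borel summable in almost every direction? The constants in Proposition \ref{p:cont} grow too fast with $\ell$ to decide this.
\item The sets $\Omega_\ell(z)$ are only upper bounds for the singular sets. Which of their points are true singularities, and what are the Stokes constants?
\item Resurgence holds whenever the rank is finite. Is there a natural necessary and sufficient condition?
\item Which hypotheses give resurgence in infinite dimension? The structures built from vertex operator super algebras in \cite[\S4]{BCHORS} are natural test cases.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AKOO} N.~Aghaei, R.~Kramer, N.~Orantin, K.~Osuga, \emph{Superconformal topological recursion}, arXiv:2511.17320.

\bibitem{ABCD} J.~E.~Andersen, G.~Borot, L.~Chekhov, N.~Orantin, \emph{The ABCD of topological recursion}, arXiv:1703.03307.

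\bibitem{Bernstein} I.~N.~Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972).

\bibitem{BBD} G.~Borot, V.~Bouchard, S.~S.~Datta, \emph{Partial Airy ideals and coloured blobbed topological recursion}, arXiv:2610.33232.

\bibitem{BEG} G.~Borot, B.~Eynard, A.~Giacchetto, \emph{The factorial growth of topological recursion}, arXiv:2409.17838.

\bibitem{BCHORS} V.~Bouchard, P.~Ciosmak, L.~Hadasz, K.~Osuga, B.~Ruba, P.~Su{\l}kowski, \emph{Super quantum Airy structures}, arXiv:1907.08913.

\bibitem{BCJ} V.~Bouchard, T.~Creutzig, A.~Joshi, \emph{Airy ideals, transvections and $\mathcal W(\mathfrak{sp}_{2N})$-algebras}, arXiv:2207.04336.

\bibitem{BK} L.~Boutet de Monvel, P.~Kr\'ee, \emph{Pseudo-differential operators and Gevrey classes}, Ann. Inst. Fourier 17 (1967).

\bibitem{Ecalle} J.~\'Ecalle, \emph{Cinq applications des fonctions r\'esurgentes}, Pr\'epublications d'Orsay (1984).

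\bibitem{GT} A.~Getmanenko, D.~Tamarkin, \emph{Microlocal properties of sheaves and complex WKB}, Ast\'erisque 356 (2013).

\bibitem{Iwaki} K.~Iwaki, \emph{Les Houches lectures on exact WKB analysis and Painlev\'e equations}, arXiv:2512.17599.

\bibitem{KSa} S.~Kamimoto, D.~Sauzin, \emph{Iterated convolutions and endless Riemann surfaces}, arXiv:1610.05453.

\bibitem{KS08} M.~Kontsevich, Y.~Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.

\bibitem{KS} M.~Kontsevich, Y.~Soibelman, \emph{Airy structures and symplectic geometry of topological recursion}, arXiv:1701.09137.

\bibitem{HFT} M.~Kontsevich, Y.~Soibelman, \emph{Holomorphic Floer theory I: exponential integrals in finite and infinite dimensions}, arXiv:2402.07343.

\bibitem{Nik} N.~Nikolaev, \emph{Geometry and resurgence of WKB solutions of Schr\"odinger equations}, arXiv:2410.17224.

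\bibitem{Pham} F.~Pham, \emph{Vanishing homologies and the $n$ variable saddlepoint method}, Proc. Sympos. Pure Math. 40 (1983).

\bibitem{Ruba} B.~Ruba, \emph{Analyticity of the free energy for quantum Airy structures}, arXiv:1906.00043.

\bibitem{Sauzin} D.~Sauzin, \emph{Nonlinear analysis with resurgent functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{Voros} A.~Voros, \emph{The return of the quartic oscillator. The complex WKB method}, Ann. Inst. H. Poincar\'e A 39 (1983).

\end{thebibliography}

\end{document}
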